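\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\HD}{\operatorname{Hdim}}
\newcommand{\CD}{\operatorname{Confdim}}
\newcommand{\FD}{\operatorname{Fdim}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ps}{p_{\mathrm{sep}}}
\newcommand{\GP}{(G,\mathcal P)}
\newcommand{\oG}{\overline G}

\begin{document}

\title[Floyd metrics and conformal dimension]{Floyd metrics and the conformal dimension of hyperbolic and relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal dimension of the boundary of a hyperbolic group is the infimum of the Hausdorff dimensions of the visual metrics coming from its Cayley graphs. In particular, conformal dimension and equivariant conformal dimension coincide.

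For a relatively hyperbolic group, the corresponding infimum is a critical exponent of $\ell^p$-cohomology, and it is upper semicontinuous under Dehn filling. This yields the exact conformal dimension of many hyperbolic groups. For example, the conformal dimensions of hyperbolic groups with property (T) are dense in a half-line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results.}
This paper determines how small the Hausdorff dimension of the boundary of a hyperbolic or relatively hyperbolic group can be made by the choice of a Floyd metric.

Let $G$ be a group with a finite symmetric generating set $S$, word metric $d_S$ and growth rate
$$\delta_{G,S}=\lim_{n\to\infty}\frac1n\log\sharp\{g: d_S(1,g)\le n\}.$$
For $0<\lambda<1$, give each edge $e$ of the Cayley graph the length $\lambda^{d_S(1,e)}$. The resulting path metric is the \emph{Floyd metric} $\rho_{S,\lambda}$. The points added by its completion form the \emph{Floyd boundary} $\partial_{S,\lambda}G$. Potyagailo and Yang \cite{PY} proved that
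\begin{equation}\label{PYformula}
\HD(\partial_{S,\lambda}G)=-\frac{\delta_{G,S}}{\log\lambda}
\end{equation}
when $G$ is relatively hyperbolic and $\lambda$ is close to $1$. Mj and Yang \cite{MY} obtained this formula whenever the Floyd boundary is infinite. The right-hand side is not an invariant of $G$. It decreases with $\lambda$, but for small $\lambda$ the boundary may collapse. We ask for its infimum over all $S$ and $\lambda$ for which no collapse occurs.

Suppose first that $G$ is non-elementary hyperbolic. Given a proper cocompact isometric action of $G$ on a proper geodesic space, a metric on $\partial G$ is \emph{visual} if it is bilipschitz equivalent to $e^{-a(\xi|\eta)}$ for some $a>0$, where $(\xi|\eta)$ is the Gromov product. All visual metrics are Ahlfors regular \cite{Coor} and quasisymmetric to one another. The \emph{conformal dimension} $\CD(G)$ is the infimum of the Hausdorff dimensions of all Ahlfors regular metrics in this quasisymmetry class. The \emph{equivariant conformal dimension} $\CD_{\rm eq}(G)$ is the infimum over visual metrics only, for all such actions. Both are set equal to $0$ for elementary groups.

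Clearly $\CD(G)\le\CD_{\rm eq}(G)$. Whether equality holds is a question recorded in Kapovich's problem list \cite{Kap}; see also \cite{HMT}. Our first result gives a positive answer, and shows that Cayley graphs suffice.

\begin{thm}\label{ThmHyp}
Let $G$ be a non-elementary hyperbolic group and $Q>\CD(G)$. There are a finite generating set $S$ and $0<\lambda<1$ such that $\partial_{S,\lambda}G=\partial G$, the Floyd metric is visual for the Cayley graph of $S$, and its Hausdorff dimension is less than $Q$. Moreover,
$$\CD(G)=\CD_{\rm eq}(G)=\inf\Big\{-\frac{\delta_{G,S}}{\log\lambda}:\ \partial_{S,\lambda}G=\partial G\Big\}.$$
\end{thm}

\begin{rem}
Thus the conformal dimension is approached by metrics in which all elements of $G$ distort cross-ratios by a uniformly bounded factor. For one-ended $G$, a theorem of Eriksson-Bique \cite{EB} allows one to omit Ahlfors regularity from the definition of $\CD(G)$.
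\end{rem}

Now let $G$ be finitely generated and hyperbolic relative to a finite, possibly empty, family $\mathcal P=\{P_1,\dots,P_m\}$. Let $\oG=G\sqcup\Lambda G$ be its compactification by the Bowditch boundary. Call $(S,\lambda)$ \emph{admissible} if some metric $\sigma$ inducing the topology of $\oG$ satisfies $\sigma\le\rho_{S,\lambda}$ on $G$. Equivalently, the identity of $G$ extends to a Floyd map onto $\oG$, and the associated shortcut pseudo-metric is a metric. Every $S$ belongs to an admissible pair \cite{Ge,GP}. Define the \emph{Floyd dimension}
$$\FD\GP=\inf\Big\{-\frac{\delta_{G,S}}{\log\lambda}:\ (S,\lambda)\text{ is admissible}\Big\}<\infty .$$

For $p>0$, let $A_p\GP$ be the space of continuous functions $f:\oG\to\mathbb R$ with
$$\sum_{g\in G}\sum_{s\in S}|f(gs)-f(g)|^p<\infty .$$
This space does not depend on $S$ and increases with $p$. Following Bourdon and Kleiner \cite{BK}, who introduced the exponent in the hyperbolic case, put
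$$\ps\GP=\inf\{p>0:\ A_p\GP\text{ separates the points of }\Lambda G\}.$$

\begin{thm}\label{ThmRel}
For every finitely generated relatively hyperbolic pair,
$$\FD\GP=\ps\GP.$$
\end{thm}

No assumption is made on the peripheral subgroups.

\begin{cor}\label{CorInv}
\begin{enumerate}
\item The Floyd dimension is invariant under quasi-isometries which coarsely preserve the family of peripheral cosets.
\item Let $G$ be a non-elementary, finitely generated, geometrically finite group of isometries of $\mathbb H^n$, with its parabolic peripheral structure. Then $\FD\GP$ is at most the critical exponent of $G$. For a lattice it equals $n-1$.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{ThmRel} shows that an upper bound for the Floyd dimension can be checked in a finite ball. Such a bound therefore survives Dehn filling. Given normal subgroups $N_i\lhd P_i$, the \emph{filling} $G'$ is the quotient of $G$ by the normal closure of their union. We write $P_i'=P_i/N_i$ and $\mathcal P'=\{P'_i\}$. A statement holds for \emph{sufficiently long} fillings if it holds whenever all the $N_i$ avoid some fixed finite subset of $G\setminus\{1\}$.

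\begin{thm}\label{ThmFill}
Let $Q>\FD\GP$. Every sufficiently long filling satisfies $\FD(G',\mathcal P')<Q$. If in addition all the $P_i'$ are hyperbolic, then
$$\max_i\CD(P_i')\le\CD(G')\le\max\big\{Q,\ \max_i\CD(P_i')\big\}.$$
\end{thm}

For instance, long hyperbolic fillings of a non-uniform lattice of $\mathbb H^n$ have conformal dimension at most $n-1+o(1)$. When some $P_i'$ has conformal dimension at least $Q$, the theorem gives an exact value.

\begin{cor}\label{CorT}
Let $G$ be a non-elementary hyperbolic group and $k\ge 1$. There is $Q_0$ such that, for every $k$-generated hyperbolic group $H$ with $\CD(H)\ge Q_0$, some hyperbolic quotient $G'$ of $G$ satisfies $\CD(G')=\CD(H)$. The conformal dimension of $G'$ is not attained by any Ahlfors regular metric.

In particular, there are hyperbolic groups with property {\rm(T)} which do not attain their conformal dimension, and whose conformal dimensions are dense in a half-line.
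\end{cor}

\subsection{Historical remarks and motivations.}
Conformal dimension was introduced by Pansu \cite{Pa}, who computed it for rank one lattices. Bourdon \cite{Bou} computed it for right-angled Fuchsian buildings. In both cases the infimum is realized by a metric adapted to the group action. Bonk and Kleiner \cite{BoK} showed that attainment has strong consequences, including Cannon's conjecture for the group concerned. Carrasco and Mackay \cite{CM} determined the conformal dimension of a group split over elementary subgroups in terms of its vertex groups, and studied attainment in that setting.

For general spaces, nearly optimal metrics are produced from combinatorial moduli of curves, by iterating a weight chosen at one scale. This idea goes back to Keith and Laakso \cite{KL}, to unpublished work of Keith and Kleiner, and to Carrasco Piaggio \cite{Ca}. Building on this, Bourdon and Kleiner \cite{BK} proved that $\ps$ equals the conformal dimension for hyperbolic groups. They also used the spaces $A_p$ to bound conformal dimensions from above. The metrics obtained by these methods are not required to be compatible with the group action. The passage from Floyd metrics or regular boundary metrics to $\ell^p$-cohomology, which is the easy direction here, is well known \cite{Gro,BP,Pu}.

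We also iterate a weight chosen at one scale, but we let the group law perform the iteration. From functions in $A_p$ we extract a finitely supported weight $w$ on $G$ with $\sum w^p<1/2$, and make each $g$ in its support a generator of length $-\log w(g)$. The bound on $\sum w^p$ controls the growth rate of this weighted word metric. The triangle inequality and an induction on the length of a path show that its Floyd metric does not collapse. The second step may be viewed as a sharp, weighted form of Gerasimov's construction of the Floyd map \cite{Ge}, in which an entourage is refined by finitely many of its translates.

We do not decide whether an attained conformal dimension is always attained by a visual metric, nor whether the Floyd dimension is lower semicontinuous under filling.

\section{Preliminaries}

\subsection{Notations and conventions}
All points of a graph are vertices, and $B(x,r)$ is a closed ball. The Gromov product is
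$$(x|y)_o=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big).$$
It satisfies $(x|y)_o+(x|o)_y=d(o,y)$. If $z(t)$ is the point at distance $t$ from $x$ on a geodesic $[x,y]$, the triangle inequality gives
\begin{equation}\label{alonggeod}
d(o,z(t))\ge (x|y)_o+|t-t_0|,\qquad t_0=(o|y)_x .
\end{equation}

We call a graph \emph{$\Delta$-hyperbolic} if its geodesic triangles are $\Delta$-slim and
$$(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-\Delta,\qquad d(o,[x,y])\le (x|y)_o+\Delta$$
for all vertices and all geodesics. Any usual definition implies this one, with a constant depending only on the original constant.

We write $A_p(G)$, $\ps(G)$ and $\FD(G)$ when $G$ is hyperbolic and $\mathcal P$ is empty. We repeatedly use that $f\in A_p\GP$ implies $\sum_g|f(gh)-f(g)|^p<\infty$ for every fixed $h\in G$.

\subsection{The cusped graph}
Choose finite symmetric generating sets $S_i$ of $P_i$, and one for $G$, denoted $S_0$, which contains them. The \emph{cusped graph} $(X,d)$ of Groves and Manning \cite{GM} is obtained from the Cayley graph of $S_0$ by attaching a \emph{horoball} to each coset $gP_i$. Its vertices are $gP_i\times\{0,1,2,\dots\}$, with level $0$ identified with the coset. Edges join $(x,k)$ to $(x,k+1)$, and join $(x,k)$ to $(y,k)$ when $0<d_{S_i}(1,x^{-1}y)\le2^k$.

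The graph $X$ is locally finite and $G$ acts freely on its vertices. A bounded set meets only finitely many horoballs. A vertex outside $G$ lies in exactly one horoball, which also contains all its neighbours.

Relative hyperbolicity means that $X$ is $\Delta$-hyperbolic for some $\Delta$. The horoballs are then $q$-quasiconvex for a common constant $q$, and each horoball $H$ accumulates at exactly one point $c_H\in\partial X$; see \cite[Section 3]{GM}. The space $\oG$ is the closure of $G$ in $X\cup\partial X$. If all the $P_i$ are infinite, then $\Lambda G=\partial X$. We allow finite $P_i$ because they occur in fillings; deleting them does not change $\oG$.

A \emph{relative edge} is a pair of distinct elements $x,y\in G$ with $x^{-1}y\in S_0\cup P_1\cup\dots\cup P_m$. A \emph{relative path} $\gamma$ is a finite concatenation of at least one relative edge, and $\gamma_-,\gamma_+$ are its endpoints. On any geodesic of $X$ between distinct elements of $G$, the vertices lying in $G$ form a relative path.

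\begin{lem}[Distant edges are small]\label{perspective}
For every $R$ there is a finite set $B_R\subset G$ containing an endpoint of every relative edge $\{x,y\}$ with $(x|y)_1\le R$.
\end{lem}

\begin{proof}
Otherwise there are such edges $\{x_n,y_n\}$ with both endpoints tending to infinity. For large $n$ we cannot have $d(x_n,y_n)=1$, so $x_n$ and $y_n$ lie in a common horoball. This horoball meets $B(1,R+\Delta+q)$, so after extraction it is a fixed horoball $H$. Then $x_n,y_n\to c_H$, and hence $(x_n|y_n)_1\to\infty$. This is a contradiction.
\end{proof}

\subsection{Projections to starlike sets}
A finite set $Y\ni1$ of vertices is \emph{$\kappa$-starlike} if each of its points is joined to $1$ by a geodesic lying within distance $\kappa$ of $Y$. Its \emph{frontier} $\Fr Y$ consists of the points of $Y$ with a neighbour outside $Y$. For each vertex $x$, choose a nearest point $\pi x\in Y$. If $x\notin Y$, then $\pi x\in\Fr Y$. Throughout we put
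\begin{equation}\label{defD}
D=2\kappa+5\Delta+1 .
\end{equation}
The next lemma is standard. What matters is that $D$ does not depend on the size of $Y$.

\begin{lem}\label{projection}
Let $Y$ be $\kappa$-starlike. For all vertices $x,y$:
\begin{enumerate}
\item $(x|\pi x)_1\ge d(1,\pi x)-D$;
\item if $d(\pi x,\pi y)\ge D$, then $(x|y)_{\pi x}\le D$.
\end{enumerate}
\end{lem}

\begin{proof}
By slimness, $Y$ is $(\kappa+\Delta)$-quasiconvex. Put $a=\pi x$ and $C=\kappa+2\Delta$. For $z\in Y$,
$$d(x,a)\le d(x,[a,z])+\kappa+\Delta\le(a|z)_x+C=d(x,a)-(x|z)_a+C .$$
So $(x|z)_a\le C$. Taking $z=1$ gives (1).

For (2), put $b=\pi y$. Then $(y|b)_a=d(a,b)-(y|a)_b\ge D-C>C+\Delta$. Since
$$C\ge(x|b)_a\ge\min\{(x|y)_a,(y|b)_a\}-\Delta,$$
we get $(x|y)_a\le C+\Delta\le D$.
\end{proof}

\section{Screens and weighted word metrics}\label{SecScreen}

In this section we introduce a finite object, called a screen. We show that a screen produces an admissible Floyd metric, and that functions in $A_p$ produce a screen.

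\subsection{Screens}
We equip $\mathbb R^k$ with the supremum norm.

\begin{defn}[Screen]\label{screen}
A \emph{$p$-screen} in the $\Delta$-hyperbolic graph $X$ consists of a $\kappa$-starlike set $Y$, for some $\kappa$, and a map $u:\Fr Y\to\mathbb R^k$, for some $k$, with the following properties. Here $D$ is given by \eqref{defD}.
\begin{enumerate}
\item[(S1)] $d(1,a)>2D+2\Delta$ for every $a\in\Fr Y$.
\item[(S2)] $\|u(a)-u(b)\|\ge2$ whenever $a,b\in\Fr Y$ and $(a|b)_1\le D+2\Delta$.
\item[(S3)] The \emph{weight}
$$w(a)=\max\{\|u(a)-u(b)\|:\ b\in\Fr Y,\ d(a,b)\le2D\},\qquad a\in\Fr Y,$$
vanishes for $a\notin G$, and $\sum_a w(a)^p<1/2$.
\end{enumerate}
\end{defn}

We extend $w$ by zero to a finitely supported function on $G$. Note that $w<1$. A relative path $\gamma$ is \emph{visible from} $g\in G$ if $(\gamma_-|\gamma_+)_g\le D$. This notion is invariant under left translation.

\begin{lem}[Subdivision]\label{subdivision}
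Given a $p$-screen, there is a non-empty finite set $B\subset G$ with the following property. Every relative path $\gamma$ which is visible from $1$ and avoids $B$ contains non-overlapping subpaths $\gamma_j$, each with fewer edges than $\gamma$, such that $\gamma_j$ is visible from an element $a_j\in G$ and
$$\sum_j w(a_j)\ge1 .$$
\end{lem}

\begin{proof}
Let $R=D+\max_{y\in Y}d(1,y)$ and $B=B_R\cup(Y\cap G)$, with $B_R$ from Lemma \ref{perspective}. Write $\gamma=(x_0,\dots,x_l)$. All the projections $\pi x_i$ lie in $\Fr Y$. Moreover
\begin{equation}\label{smallstep}
d(\pi x_i,\pi x_{i+1})<D\qquad(0\le i<l).
\end{equation}
Otherwise Lemma \ref{projection}(2) would give $(x_i|x_{i+1})_1\le R$, and $\gamma$ would meet $B_R$.

By hyperbolicity,
$$D\ge(x_0|x_l)_1\ge\min\{(x_0|\pi x_0)_1,\ (\pi x_0|\pi x_l)_1,\ (\pi x_l|x_l)_1\}-2\Delta .$$
The first and third terms in the minimum exceed $D+2\Delta$, by (S1) and Lemma \ref{projection}(1). Hence $(\pi x_0|\pi x_l)_1\le D+2\Delta$, and (S2) gives
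\begin{equation}\label{totalosc}
\|u(\pi x_0)-u(\pi x_l)\|\ge2 .
\end{equation}

Put $t_0=0$. Given $t_j$, put $a_j=\pi x_{t_j}$, and let $t_{j+1}$ be the first $t>t_j$ with $d(a_j,\pi x_t)\ge D$. Let $t_r$ be the last index so defined. By \eqref{smallstep},
$$D\le d(a_j,a_{j+1})<2D\quad(j<r),\qquad d(a_r,\pi x_l)<D .$$
Thus \eqref{totalosc} implies $\sum_{j\le r}w(a_j)\ge2$. As $w(a_r)<1$, we obtain $\sum_{j<r}w(a_j)>1$.

Keep only the indices $j<r$ with $w(a_j)>0$. There are at least two of them, since $w<1$. For each of them $a_j\in G$ by (S3), and $\gamma_j=(x_{t_j},\dots,x_{t_{j+1}})$ is visible from $a_j$ by Lemma \ref{projection}(2). These subpaths do not overlap and each has at least one edge. So each is shorter than $\gamma$.
\end{proof}

\subsection{From a screen to a Floyd metric}

\begin{prop}\label{screenFloyd}
If $X$ contains a $p$-screen, then $\FD\GP\le p$.
\end{prop}

\begin{proof}
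The proof has four steps.

\textbf{Step 1: a weighted word metric of growth at most $p$.}
Let $T$ be the union of $S_0$, the support of $w$, and the inverse of that support. For $t\in T$ put
$$W(t)=\max\{w(t),w(t^{-1}),\varepsilon\}.$$
By (S3), we can choose $\varepsilon>0$ so small that
$$\sum_{t\in T}W(t)^p\le2\sum_g w(g)^p+\varepsilon^p\,\sharp T<1 .$$
Give $t\in T$ the positive length $-\log W(t)$, and let $d_w$ be the resulting left-invariant weighted word metric on $G$. It is bilipschitz equivalent to $d_{S_0}$, so $d_w\ge c\,d$ on $G$ for some $c>0$. By construction,
\begin{equation}\label{dominates}
e^{-d_w(1,g)}\ge w(g)\qquad(g\in G).
\end{equation}
Representing each element by a shortest word gives
\begin{equation}\label{growth}
\sum_{g\in G}e^{-p\,d_w(1,g)}\le\sum_{n\ge0}\Big(\sum_{t\in T}W(t)^p\Big)^n<\infty .
\end{equation}

\textbf{Step 2: visible paths are long.}
For a relative edge $e$, let $d_w(g,e)$ be the distance from $g$ to its nearer endpoint. For a relative path put
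$$L_g(\gamma)=\sum_{e\in\gamma}e^{-d_w(g,e)},$$
where edges are counted with multiplicity. Then
\begin{equation}\label{basechange}
L_{hg}(h\gamma)=L_g(\gamma),\qquad L_1(\gamma)\ge e^{-d_w(1,g)}L_g(\gamma).
\end{equation}
Let $B$ be given by Lemma \ref{subdivision}, and put $c_0=\min_{b\in B}e^{-d_w(1,b)}$.

\begin{claim}
If $\gamma$ is visible from $g\in G$, then $L_g(\gamma)\ge c_0$.
\end{claim}

\begin{proof}[Proof of the Claim]
We use strong induction on the number of edges of $\gamma$, for all $g$ simultaneously. By translation, assume $g=1$. If $\gamma$ meets $B$, one of its edges already contributes at least $c_0$. Otherwise Lemma \ref{subdivision} provides shorter paths $\gamma_j$ visible from elements $a_j$. By \eqref{basechange}, \eqref{dominates} and the induction hypothesis,
$$L_1(\gamma)\ge\sum_jL_1(\gamma_j)\ge\sum_jw(a_j)L_{a_j}(\gamma_j)\ge c_0\sum_jw(a_j)\ge c_0 .\qedhere$$
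\end{proof}

\textbf{Step 3: a metric on $\oG$.}
For distinct $x,y\in G$, let $\sigma(x,y)$ be the infimum of $L_1(\gamma)$ over relative paths from $x$ to $y$. Put $\sigma(x,x)=0$. Take a geodesic $[x,y]$ in $X$, and let $z_0,\dots,z_l$ be its vertices in $G$. Using this relative path, the bound $d_w\ge c\,d$, and \eqref{alonggeod}, we find a constant $C$ with
\begin{equation}\label{sigmaupper}
\sigma(x,y)\le2\sum_ie^{-c\,d(1,z_i)}\le Ce^{-c(x|y)_1}.
\end{equation}

Conversely, suppose $(x|y)_1\le R$. Then $[x,y]$ meets $B(1,R+\Delta)$, so $(z_i|z_{i+1})_1\le R+\Delta$ for some $i$. By Lemma \ref{perspective}, one of $z_i,z_{i+1}$ is an element $g$ of $B_{R+\Delta}$. Since $(x|y)_g=0$, every relative path from $x$ to $y$ is visible from $g$. The Claim and \eqref{basechange} give
\begin{equation}\label{sigmalower}
\sigma(x,y)\ge c_0\min_{g\in B_{R+\Delta}}e^{-d_w(1,g)}>0 .
\end{equation}

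By \eqref{sigmaupper}, $\sigma$ extends to a continuous pseudo-metric on $\oG$. By \eqref{sigmalower}, the extension separates points. As $\oG$ is compact, $\sigma$ is a metric inducing its topology.

\textbf{Step 4: removing the weights.}
Let $M$ be the largest length of a generator in $T$. For $R>M$ put
$$S=\{g\ne1:\ d_w(1,g)\le R\},\qquad\lambda=e^{-(R-M)} .$$
The set $S$ is a finite symmetric generating set. A shortest weighted word can be cut into blocks whose lengths, except for the last, lie in $(R-M,R]$. Therefore
$$\frac{d_w(1,g)}{R}\le d_S(1,g)\le\frac{d_w(1,g)}{R-M}+1 .$$
The first inequality and \eqref{growth} give $\delta_{G,S}\le pR$. The second gives $e^{-d_w(1,g)}\le\lambda^{-1}\lambda^{d_S(1,g)}$.

Each $s\in S$ is an $S_0$-word of bounded length. So there are constants $C',C''$, depending on $R$, such that
$$\sigma(g,gs)\le C'e^{-d_w(1,g)}\le C''\lambda^{d_S(1,g)}\qquad(g\in G,\ s\in S).$$
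Hence $\sigma/C''\le\rho_{S,\lambda}$, and $(S,\lambda)$ is admissible. Finally,
$$\FD\GP\le-\frac{\delta_{G,S}}{\log\lambda}\le\frac{pR}{R-M}.$$
Letting $R\to\infty$ proves the proposition.
\end{proof}

\subsection{Existence of screens}

\begin{prop}\label{screenexists}
Suppose that all the $P_i$ are infinite and that $A_p\GP$ separates the points of $\Lambda G$. Then $X$ contains a $p$-screen, for any constant $\Delta$ for which it is $\Delta$-hyperbolic.
\end{prop}

\begin{proof}
Put $\kappa=q+\Delta$, with $q=0$ if there are no horoballs, and define $D$ by \eqref{defD}. We choose in turn a map $f$, a radius $n$, the map $u$, and a larger radius $N$.

\emph{The map $f$.} Let $\mathcal K\subset\partial X\times\partial X$ be the set of limits of pairs of vertices $(a_j,b_j)$, both tending to infinity, with $(a_j|b_j)_1\le D+2\Delta$. It is compact and disjoint from the diagonal. Since $\partial X=\Lambda G$, there are $f_1,\dots,f_k\in A_p\GP$ such that $f=(f_1,\dots,f_k)$ satisfies $\|f(\xi)-f(\eta)\|>3$ on $\mathcal K$. Extend $f$ continuously from the closed set $\oG$ to $X\cup\partial X$.

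\emph{The radius $n$.} For $a\in G$ put
$$\omega(a)=\max\{\|f(a)-f(b)\|:\ b\in G,\ d(a,b)\le2D\}.$$
The elements $a^{-1}b$ occurring here form a finite set, so $\sum_a\omega(a)^p<\infty$. Choose an integer $n>2D+2\Delta$ so large that
\begin{equation}\label{tail}
\sum_{a\in G,\ d(1,a)\ge n}\omega(a)^p<\frac12 ,
\end{equation}
and so large that, for all vertices $a,b$ at distance at least $n$ from $1$,
\begin{equation}\label{separated}
(a|b)_1\le D+2\Delta\ \Longrightarrow\ \|f(a)-f(b)\|>3 .
\end{equation}
The second condition can be met by the definition of $\mathcal K$ and compactness.

\emph{The map $u$.} Let $\mathcal H$ be the finite family of horoballs meeting $B(1,n)$. Choose an open set $E\subset\mathbb R$ of measure at most $1$ containing all the numbers $f_i(c_H)$, $H\in\mathcal H$. Put
$$\phi(t)=\int_0^t\mathbf 1_{\mathbb R\setminus E},\qquad u=(\phi\circ f_1,\dots,\phi\circ f_k).$$
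For all $a,b$ we have
\begin{equation}\label{flatten}
\|f(a)-f(b)\|-1\le\|u(a)-u(b)\|\le\|f(a)-f(b)\| .
\end{equation}
Also $u$ is constant near each $c_H$ with $H\in\mathcal H$. So there is an integer $N>n$ such that
\begin{equation}\label{flat}
u\text{ is constant on }B(a,2D)\text{ whenever }a\in H\in\mathcal H\text{ and }d(1,a)=N .
\end{equation}

\emph{The set $Y$.} Put
$$\Omega=B(1,n)\cup\bigcup_{H\in\mathcal H}H,\qquad Y=\Omega\cap B(1,N).$$
For $y\in Y$, a geodesic $[1,y]$ lies within distance $\kappa$ of $\Omega$. This is clear if $y\in B(1,n)$. If $y\in H\in\mathcal H$, it follows from slimness of a triangle with third vertex in $H\cap B(1,n)$. Thus a point of $[1,y]$ at distance at most $N-\kappa$ from $1$ is within $\kappa$ of $Y$. Every other point of $[1,y]$ is within $\kappa$ of $y$. So $Y$ is $\kappa$-starlike.

Every $a\in\Fr Y$ satisfies $d(1,a)\ge n$, which gives (S1). Property (S2) follows from \eqref{separated} and \eqref{flatten}.

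It remains to check (S3). If $a\in\Fr Y\setminus G$, the unique horoball containing $a$ belongs to $\mathcal H$ and contains all neighbours of $a$. This forces $d(1,a)=N$, so $w(a)=0$ by \eqref{flat}. Now let $a\in\Fr Y\cap G$, and let $b\in\Fr Y$ satisfy $d(a,b)\le2D$. If $b\notin G$, then $u(a)=u(b)$ by \eqref{flat} applied at $b$. If $b\in G$, then $\|u(a)-u(b)\|\le\omega(a)$ by \eqref{flatten}. Hence $w(a)\le\omega(a)$, and \eqref{tail} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{ThmHyp} and \ref{ThmRel}}

\begin{proof}[Proof of Theorem \ref{ThmRel}]
We may delete the finite members of $\mathcal P$. For $p>\ps\GP$, Propositions \ref{screenexists} and \ref{screenFloyd} give $\FD\GP\le p$.

Conversely, let $(S,\lambda)$ be admissible, with metric $\sigma$, and let $p>-\delta_{G,S}/\log\lambda$. For $\xi\in\Lambda G$, the function $f=\sigma(\xi,\cdot)$ is continuous on $\oG$ and satisfies
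$$\sum_{g,s}|f(gs)-f(g)|^p\le\sharp S\sum_g\lambda^{p(d_S(1,g)-1)}<\infty .$$
These functions separate points, so $\ps\GP\le p$.
\end{proof}

The next lemma is a version of a known fact; compare \cite{BP,BK}. We state it for box dimension, which will be useful in Section \ref{SecFill}.

\begin{lem}\label{boxdim}
Let $G$ be non-elementary hyperbolic, and let $\theta$ be a metric on $\partial G$ quasisymmetric to a visual metric. Then $\ps(G)$ is at most the upper box dimension of $(\partial G,\theta)$. In particular, $\ps(G)\le\CD(G)$.
\end{lem}

\begin{proof}
Write $|g|=d_{S_0}(1,g)$, and let $\varrho$ be a visual metric of parameter $a$ for this word metric. Each $g$ lies within a uniform distance of a geodesic ray from $1$; call its endpoint $\xi_g$. Then $\xi_g\to\xi$ whenever $g\to\xi\in\partial G$. For suitable constants $C_1,C_2$, the $\varrho$-ball $U_g$ with centre $\xi_g$ and radius $C_1e^{-a|g|}$ contains all $\xi_{gs}$ with $s\in S_0$, and each point lies in at most $C_2$ of the balls $U_g$ with a given value of $|g|$.

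Put $t_g=\max_{s\in S_0}\theta(\xi_g,\xi_{gs})$. By quasisymmetry, there is $C_3$ such that $\theta(\xi_g,\zeta)\ge t_g/C_3$ for all $\zeta\notin U_g$. Quasisymmetric maps of uniformly perfect compact spaces are H\"older \cite[Chapter 11]{He}. So $t_g\le2^{C_4-\alpha|g|}$ for some $\alpha>0$ and $C_4$.

Let $p>Q$, where $Q$ exceeds the upper box dimension of $\theta$. For $j\ge-C_4-1$, cover $\partial G$ by $O(2^{jQ})$ sets of $\theta$-diameter less than $2^{-j-1}/C_3$. If $2^{-j-1}<t_g\le2^{-j}$, any one of these sets containing $\xi_g$ lies in $U_g$. Hence there are $O(2^{jQ})$ such elements $g$ on each sphere, and
$$\sum_gt_g^p\le C\sum_{n\ge0}\ \sum_{j\ge\alpha n-C_4-1}2^{j(Q-p)}<\infty .$$
Therefore the functions $g\mapsto\theta(\zeta,\xi_g)$, $\zeta\in\partial G$, extend to elements of $A_p(G)$. They separate the points of $\partial G$.

For the last assertion, note that an Ahlfors $Q$-regular compact space has box dimension $Q$.
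\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHyp}]
By Proposition \ref{visual} in the Appendix, $(S,\lambda)$ is admissible exactly when $\partial_{S,\lambda}G=\partial G$, and the Floyd metric is then visual with parameter $-\log\lambda$. By \cite{Coor}, it is Ahlfors regular of dimension $-\delta_{G,S}/\log\lambda$. Together with Theorem \ref{ThmRel} and Lemma \ref{boxdim}, this gives
$$\CD(G)\le\CD_{\rm eq}(G)\le\FD(G)=\ps(G)\le\CD(G).$$
All assertions of the theorem follow.
\end{proof}

The equality $\ps(G)=\CD(G)$ also holds for elementary hyperbolic groups, where both sides vanish.

\begin{lem}[Monotonicity]\label{monotone}
Let $(G_1,\mathcal P_1)$ and $(G_2,\mathcal P_2)$ be relatively hyperbolic. Suppose that a quasi-isometric embedding $\psi:G_1\to G_2$ extends to a continuous map $\oG_1\to\oG_2$ which is injective on $\Lambda G_1$. Then $\ps(G_1,\mathcal P_1)\le\ps(G_2,\mathcal P_2)$.
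\end{lem}

\begin{proof}
The map $\psi$ has fibres of bounded cardinality and sends adjacent vertices to vertices at bounded distance. Thus composition with $\psi$ maps $A_p(G_2,\mathcal P_2)$ into $A_p(G_1,\mathcal P_1)$. It also sends $\Lambda G_1$ injectively into $\Lambda G_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorInv}]
A quasi-isometry as in (1) extends to a quasi-isometry of cusped graphs \cite{HH}. Apply Lemma \ref{monotone} in both directions, and then Theorem \ref{ThmRel}.

For (2), use the ball model. The orbit map $g\mapsto g0$ extends continuously to $\oG$ and identifies $\Lambda G$ with the limit set. The Euclidean distance between $g0$ and $gs0$ is $O(e^{-d_{\mathbb H^n}(0,g0)})$. So the Euclidean coordinates lie in $A_p\GP$ for every $p$ above the critical exponent. This proves the upper bound, which equals $n-1$ for a lattice.

For any admissible pair, Bourdon's covering argument in \cite{PY} gives
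$$\HD(\Lambda G,\sigma)\le-\frac{\delta_{G,S}}{\log\lambda}.$$
Indeed, $\Lambda G$ is covered by the $\sigma$-balls of radius $\lambda^j/(1-\lambda)$ centred on the word sphere of radius $j$. For a lattice, $\Lambda G$ is an $(n-1)$-sphere, so its Hausdorff dimension is at least $n-1$.
\end{proof}

\section{Dehn fillings and conformal dimension}\label{SecFill}

\subsection{Extending functions from peripheral subgroups}
In this subsection $G$ is hyperbolic, and is also hyperbolic relative to $\mathcal P$. The $P_i$ are then quasiconvex. Write $\widehat G=G\cup\partial G$. The identity of $G$ extends to a continuous equivariant surjection $\widehat G\to\oG$. Its fibre over the parabolic point fixed by $gP_ig^{-1}$ is $g\partial P_i$, and all its other fibres are single points \cite{GP,Tr}. We regard $A_p\GP$ as a subspace of $A_p(G)$.

\begin{prop}\label{combination}
In this situation,
$$\max_i\CD(P_i)\le\CD(G)\le\max\big\{\FD\GP,\ \max_i\CD(P_i)\big\}.$$
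\end{prop}

\begin{proof}
By Theorems \ref{ThmHyp} and \ref{ThmRel}, we may replace all dimensions by the exponents $\ps$. The first inequality is then Lemma \ref{monotone}.

Let $p$ exceed the right-hand side. Points of $\partial G$ in different fibres are separated by $A_p\GP$. By translation, it remains to separate two points of $\partial P$, where $P$ is an infinite member of $\mathcal P$. Some $f\in A_p(P)$ does this. We construct $F\in A_p(G)$ equal to $f$ on $\partial P$.

Let $K$ be the closure in $\widehat G$ of the set of $x\in G$ for which $1$ is a nearest point of $P$, in the word metric. Then $G\subset PK$. By quasiconvexity, $K\cap\partial P=\emptyset$. So the image of $K$ in $\oG$ avoids the parabolic point $c$ of $P$.

The space $A_p\GP$ separates $c$ from every other point of $\oG$. It is closed under finite maxima and under composition with Lipschitz functions. By compactness, it contains a function $0\le\phi\le1$ which equals $1$ on the image of $K$ and vanishes near $c$. Let $C\subset\widehat G$ be the support of $\phi$, and put $C'=C\cup(C\cap G)S_0$. These sets are compact and disjoint from $\partial P$. The group $P$ acts properly on $\widehat G\setminus\partial P$, so
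$$Z=\{a\in P:\ aC'\cap C'\ne\emptyset\}$$
is finite.

Put $\phi_a(x)=\phi(a^{-1}x)$. The locally finite sum $\Phi=\sum_{a\in P}\phi_a$ is at least $1$ on $G$, hence on $\widehat G\setminus\partial P$. Define
$$F=\frac1\Phi\sum_{a\in P}f(a)\phi_a\ \text{ on }\widehat G\setminus\partial P,\qquad F=f\ \text{ on }\partial P .$$

We check continuity at $\xi\in\partial P$. Suppose $x_n\notin\partial P$ and $x_n\to\xi$, and choose any $a_n\in P$ with $x_n\in a_nC$. Then $a_n$ leaves every finite set. Pass to a subsequence along which $a_n\to\xi'$ and $a_n^{-1}\to\xi''$. Both limits lie in $\partial P$. As $\xi''\notin C$, the convergence property gives $a_nC\to\xi'$ uniformly, so $\xi'=\xi$. Since $F(x_n)$ is an average of values $f(a_n)$ of this kind, $F(x_n)\to f(\xi)$.

Now let $x,y\in G$ be adjacent. The definition of $F$ gives
$$\Phi(y)\big(F(y)-F(x)\big)=\sum_{a\in P}\big(f(a)-F(x)\big)\big(\phi_a(y)-\phi_a(x)\big).$$
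If $\phi_a(x)$ or $\phi_a(y)$ is non-zero, then $x\in aC'$. There are at most $\sharp Z$ such elements $a$. For each of them,
$$|f(a)-F(x)|\le\omega(a):=\max_{z\in Z}|f(a)-f(az)| .$$
Summing over edges, we obtain
$$\sum_{\{x,y\}}|F(y)-F(x)|^p\le(\sharp Z)^p\sum_{a\in P}\omega(a)^p\sum_{\{x,y\}}|\phi(y)-\phi(x)|^p<\infty .$$
Thus $F\in A_p(G)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{ThmFill}}
We may assume that the $P_i$ are infinite. We use the following form of the Dehn filling theorem of Osin \cite{Os} and Groves--Manning \cite{GM}. For the uniformity of the constant, see \cite[Proposition 2.3]{AGM} and \cite[Section 2]{GMS}.

\begin{lem}\label{filling}
There is $\Delta$ such that, for every $R$, all sufficiently long fillings have the following properties. Each $P_i'$ embeds in $G'$. The cusped graph $X'$ of $(G',\mathcal P')$, built from the images of $S_0,\dots,S_m$, is $\Delta$-hyperbolic. The kernel $K$ of $G\to G'$ meets the ball $B(1,R)$ of $X$ only in $1$.
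\end{lem}

Enlarge $\Delta$ so that $X$ is also $\Delta$-hyperbolic. Choose $p$ with $\FD\GP<p<Q$. By Theorem \ref{ThmRel} and Proposition \ref{screenexists}, $X$ contains a $p$-screen $(Y,u)$. Fix $N$ with $Y\subset B(1,N-1)$, and apply Lemma \ref{filling} with $R=4N$.

Up to loops and multiple edges, $X'$ is the quotient $K\backslash X$. If $x,y\in B(1,N)$ and $k\in K$ satisfy $d(x,ky)\le d(x,y)$, then $d(1,k)\le4N$, so $k=1$. Hence the quotient map sends $B(1,N)$ isometrically onto the corresponding ball of $X'$. It also preserves levels in horoballs.

The starlike property, the frontier and conditions (S1)--(S3) depend only on this ball, on its level $0$ vertices, and on $\Delta$. So the image of $(Y,u)$ is a $p$-screen in $X'$. Proposition \ref{screenFloyd} now gives
$$\FD(G',\mathcal P')\le p<Q.$$
If the $P_i'$ are hyperbolic, then so is $G'$ \cite{Os}, and Proposition \ref{combination} gives the remaining inequalities. \qed

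\subsection{Proof of Corollary \ref{CorT}}
After factoring out the maximal finite normal subgroup of $G$, we may assume it is trivial. By \cite[Theorem 2.24]{DGO}, $G$ contains hyperbolically embedded free subgroups of every finite rank. These are quasiconvex and almost malnormal, so $G$ is hyperbolic relative to any one of them \cite{Bow}. Choose one,
$$P=F(a_1,\dots,a_l,x,y),$$
with $l\ge k$ larger than the rank of $G$. Put $Q_0=\FD(G,\{P\})+1$. Let $E\subset P\setminus\{1\}$ be a finite set such that Theorem \ref{ThmFill}, with $Q=Q_0$, applies to all fillings whose kernel in $P$ avoids $E$.

Let $H=\langle h_1,\dots,h_l\rangle$ be hyperbolic, with $\CD(H)\ge Q_0$. The group $P$ is discriminated by its retractions onto $F(x,y)$ \cite{Ba}. So some retraction $r:P\to F(x,y)$ kills no element of $E$. Define an epimorphism
$$P\to P'=H*F(x,y),\qquad x\mapsto x,\quad y\mapsto y,\quad a_i\mapsto h_i\,r(a_i).$$
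Its composition with the projection to $F(x,y)$ is $r$, so its kernel avoids $E$. Let $G'$ be the corresponding filling.

In the cusped graph of $(P',\{H\})$, every edge labelled $x$ or $y$ is separating. The indicator functions of the resulting half-spaces lie in $A_p(P',\{H\})$ for all $p$. They separate boundary points, since a geodesic line cannot stay in one horoball. Thus $\FD(P',\{H\})=0$. Proposition \ref{combination} and Theorem \ref{ThmFill} now give
$$\CD(G')=\CD(P')=\CD(H).$$

Non-attainment follows from a standard porosity argument; compare \cite{CM}. Suppose that $\theta$ is an Ahlfors regular metric of dimension $Q=\CD(G')$ in the quasisymmetry class of $\partial G'$. The subgroup $H$ is quasiconvex and has infinite index in $G'$. Its limit set is therefore porous for visual metrics, and hence for $\theta$. A porous subset of a compact Ahlfors $Q$-regular space has upper box dimension less than $Q$ \cite[Lemma 5.8]{DS}. Lemma \ref{boxdim} then gives $\CD(H)=\ps(H)<Q$, a contradiction.

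For the last assertion, take $G$ to be a cocompact lattice in $\mathrm{Sp}(2,1)$. All its quotients have property (T). For $m\ge5$ and $n\ge3$, consider
$$H_{m,n}=\langle s_i,\ i\in\mathbb Z/m\ \mid\ s_i^n,\ [s_i,s_{i+1}]\rangle\rtimes\mathbb Z/m ,$$
where $\mathbb Z/m$ permutes the generators cyclically. This group is $2$-generated and hyperbolic. By Bourdon \cite{Bou},
$$\CD(H_{m,n})=1+\frac{\log(n-1)}{\operatorname{arccosh}\frac{m-2}2}.$$
These numbers are dense in $(1,\infty)$. The first part, with $k=2$, realizes all those that are at least $Q_0$. \qed

\section{Appendix: admissible Floyd metrics are visual}

For $\lambda$ close to $1$, the comparison between Floyd and visual metrics is proved in the appendix of \cite{PY}. We need it for every admissible $\lambda$.

\begin{prop}\label{visual}
Let $G$ be hyperbolic and $\mathcal P$ empty. Then $(S,\lambda)$ is admissible if and only if the identity of $G$ extends to a homeomorphism from the Floyd completion to $G\cup\partial G$. In this case $\rho_{S,\lambda}$ is bilipschitz equivalent on $\partial G$ to $\lambda^{(\xi|\eta)_1}$, where the Gromov product is taken for $d_S$.
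\end{prop}

\begin{proof}
Write $\rho=\rho_{S,\lambda}$, and let $\rho_g$ be the Floyd metric based at $g$. If the homeomorphism exists, $\sigma=\rho$ shows admissibility.

Conversely, let $\sigma\le\rho$ be a metric inducing the topology of $G\cup\partial G$. Summing along a geodesic and using \eqref{alonggeod} gives
$$\rho(x,y)\le C\lambda^{(x|y)_1}\qquad(x,y\in G).$$
By compactness, there is $c>0$ such that $\sigma(x,y)\ge c$ whenever $x\ne y$ and $(x|y)_1=0$. For arbitrary $x\ne y$, choose $g\in[x,y]$ with $d_S(1,g)\le(x|y)_1+\Delta$, where $\Delta$ is a hyperbolicity constant of the Cayley graph. Then
$$\rho(x,y)\ge\lambda^{d_S(1,g)}\rho_g(x,y)=\lambda^{d_S(1,g)}\rho(g^{-1}x,g^{-1}y)\ge c\,\lambda^{\Delta}\lambda^{(x|y)_1}.$$
The two estimates identify the Floyd completion with $G\cup\partial G$, and they pass to the boundary.
\end{proof}

\end{document}
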